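\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem*{reftheorem}{Theorem}
\newtheorem*{reflemma}{Lemma}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\newtheorem*{thmthree}{Theorem 3}
\newtheorem{example}{Example}
\newtheorem{ML}{Main Lemma}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\V}{\mathbb{V}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HC}{\mathcal{H}}
\newcommand{\Fill}{\operatorname{Fill}}

\title[Minimax volumes of all cohomology classes]{Minimax volumes of all mod 2 cohomology classes of the space of cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} We determine, up to a factor depending only on $n$, the minimax volume of every mod 2 cohomology class of the space of relative mod 2 $k$-cycles in the unit $n$-ball. For a single tower of Steenrod squares, this removes the $\epsilon$ from an estimate of Guth. For a product of distinct towers, the minimax volumes of the factors add.
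\end{abstract}

\maketitle

Take the real algebraic curves of degree $d$ in a horizontal plane, and move the plane up through the unit 3-ball. Each curve in this family meets the ball in length at most a constant times $d$. The family is topologically complicated, and its complexity is recorded by iterated Steenrod squares. Guth \cite{Gu} showed that any family with the same complexity contains a curve of length at least $c(\epsilon) d^{1-\epsilon}$. We will see that the true bound is $cd$, and we will answer the corresponding question for every mod 2 cohomology class and in all dimensions.

Fix $1 \le k \le n-1$. Let $Z(k,n)$ be the space of relative flat $k$-cycles mod 2 in the unit $n$-ball, as defined in \cite{Gu}, and write $|z|$ for the volume of a cycle. A family is a continuous map $F$ from a simplicial complex $X$ to $Z(k,n)$. It detects a class $\alpha \in H^*(Z(k,n);\Z_2)$ if $F^*\alpha \ne 0$. The minimax volume of $\alpha$ is
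$$\V(\alpha) = \inf_{F^*\alpha \ne 0} \ \sup_{x \in X} |F(x)|.$$

By the Almgren isomorphism theorem (\cite{A}; see \cite[Section 3]{GL} for mod 2 coefficients), $Z(k,n)$ has the weak homotopy type of $K(\Z_2,n-k)$. Let $a = a(k,n)$ be its fundamental class, of degree $n-k$. On classes of degree $d \ge i$ we write $Sq_i = Sq^{d-i}$, and $Sq_i^P$ denotes the $P$-fold iterate. An {\it index} is a tuple $Q = (Q_0, \dots, Q_{n-k-1})$ of non-negative integers. Each index has a {\it tower} $a_Q$ and a {\it weight} $w(Q)$:
$$a_Q = Sq_0^{Q_0} \cdots Sq_{n-k-1}^{Q_{n-k-1}} a, \qquad w(Q) = \prod_{i=0}^{n-k-1} 2^{\frac{n-k-i}{n-i} Q_i}.$$

Gromov \cite{G3} proved that $\V(a^p)$ is comparable to $p^{\frac{n-k}{n}}$. The main theorem of \cite{Gu} says that for every $\epsilon > 0$,
$$c(n,\epsilon)\, w(Q)^{1-\epsilon} \le \V(a_Q) \le C(n)\, w(Q).$$
Since then, the estimate for cup powers has been refined to a Weyl law, in increasing generality, by Liokumovich, Marques and Neves \cite{LMN}, Guth and Liokumovich \cite{GL}, Staffa \cite{Sta}, and Wu \cite{W}. Cheng \cite{C} has represented Steenrod operations by explicit maps between spaces of cycles. For classes other than cup powers, however, the estimates in \cite{Gu} are the best I know of. Guth expected that the $\epsilon$ could be removed \cite[Section 4]{Gu}, and Gromov calls the loss probably redundant in \cite{G5}.

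Our first theorem confirms this expectation. Like Guth's Steenrod Tower Theorem, which it sharpens, it is stated for a variant $\V^+ \le \V$ whose definition is recalled in Section 1. We write $A \sim B$ if $c(n) B \le A \le C(n) B$.

\begin{thmone} If $\alpha$ is a class of positive degree, $0 \le i \le n-k-1$ and $P \ge 0$, then
$$\V^+(Sq_i^P \alpha) \ge c(n)\, 2^{\frac{n-k-i}{n-i} P}\, \V^+(\alpha).$$
In particular, $\V(a_Q) \sim w(Q)$ for every index $Q$.
\end{thmone}

The towers are only a small part of the cohomology ring. For a finite set $S$ of indices, put
$$a_S = \prod_{Q \in S} a_Q, \qquad W(S) = \sum_{Q \in S} w(Q).$$
By Serre's theorem \cite{Se}, the cohomology is a polynomial ring on the towers with $Q_0 = 0$. Since $Sq_0$ is the cup square, writing exponents in base two shows that the classes $a_S$ are exactly the monomials. So every class is, in a unique way, a sum of distinct $a_S$. Our main result is the following.

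\begin{thmtwo} Let $\mathcal{S}$ be a finite non-empty collection of finite non-empty sets of indices. Then
$$\V \Bigl( \sum_{S \in \mathcal{S}} a_S \Bigr) \sim \min_{S \in \mathcal{S}} \ \sum_{Q \in S} w(Q).$$
\end{thmtwo}

The constants do not depend on the degree, on the number of monomials, or on the number of factors in a monomial. Here are three illustrations.

\begin{example} Monomials. \end{example}

Let $Q^1, \dots, Q^N$ be distinct indices with first entry zero. Expanding the exponents in base two gives
$$\V(a_{Q^1}^{p_1} \cdots a_{Q^N}^{p_N}) \sim \sum_{j=1}^N p_j^{\frac{n-k}{n}} w(Q^j).$$
The cost of repeating one generator is sublinear, as in Gromov's theorem, but there is no such saving between different generators.

\begin{example} Many towers of equal weight. \end{example}

For curves in the 3-ball, $w(Q) = 2^{2Q_0/3 + Q_1/2}$. The $N$ indices $(3j, 4N-4j)$, $1 \le j \le N$, all have weight $4^N$, so the product of their towers has minimax volume $\sim N 4^N$. The Cup Product Theorem of \cite{Gu}, which assigns disjoint balls to the factors, gives only $N^{2/3} 4^N$, even when combined with Theorem 1.

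\begin{example} Classes of a given degree. \end{example}

Every non-zero class $\alpha$ of degree $d > 0$ obeys
$$c(n)\, d^{\frac{1}{k+1}} \le \V(\alpha) \le C(n)\, d^{\frac{n-k}{n}},$$
and both bounds are attained, up to constants, in infinitely many degrees. We check this in Section 5.

\vskip5pt

Theorem 2 also tells us how much of the cohomology is visible below a given volume. Let $b(V)$ be the rank of the restriction map from $H^*(Z(k,n))$ to the cohomology of the subspace $\{ |z| \le V \}$.

\begin{thmthree} As $V \to \infty$,
$$\log_2 b(V) = (1 + o(1)) \binom{n}{k} \frac{(\log_2 V)^{n-k}}{(n-k)!}.$$
\end{thmthree}

Let us describe the proofs. Guth handles $Sq_i^P$ one square at a time, by bisecting convex sets through $P$ generations. The $\epsilon$ is the price of controlling the shapes of the pieces. We handle all $P$ squares at once. For each cycle, we record the set of places where it is locally large. If these sets have small $(n-i)$-dimensional Hausdorff content at scale $\delta$, we can use them to map the parameter space to a complex $Y$ of dimension less than $\delta^{-(n-i)}$. A random $i$-simplex usually misses such a set, and from this we deduce that $\alpha$ vanishes over the $i$-skeleton of $Y$. Then $Sq_i^P \alpha$ vanishes over the $(i + 2^P - 1)$-skeleton, which is all of $Y$ once $2^P \ge \delta^{-(n-i)}$.

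For a product of towers, we need to know that different towers are paid for by different portions of the volume. An index corresponds to a sequence of scales at which the cycle starts to look like a set of higher dimension. At each such scale its Hausdorff content drops, and the drops at different scales telescope.

For the upper bounds we add together the families of bent planes from \cite{Gu}. The new point there is to choose the summands so that the monomials of a given class cannot cancel one another.

Some of the ingredients are borrowed. The way Steenrod squares raise filtration is classical in the theory of spectral sequences (Araki, V\'azquez; see \cite{Si}). Choosing cone points by averaging goes back to Federer and Fleming, and the form used here is close to Gromov's random fillings \cite{G4} and to Karasev's version of them \cite{K}. The principle that a set of small Hausdorff content behaves like a set of low dimension appears, for example, in \cite{LLNR}. The submodularity of dyadic content is known (see \cite{YY}), and the recursion in Section 3 is the one from the proof of Frostman's lemma. We prove the forms of these facts that we need.

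Section 1 collects background and introduces carriers. Section 2 proves Theorem 1. Sections 3 and 4 prove the lower and upper bounds in Theorem 2. Section 5 proves Theorem 3.

\vskip3pt

Notation: Coefficients are always $\Z_2$. The letters $c$ and $C$ denote positive constants depending only on $n$, which may change from line to line. A dyadic number is an integer power of 2. Cubes are parallel to the axes, and dyadic cubes are closed. We write $\ell(J)$ for the side of a cube $J$, $I^n$ for $[0,1]^n$, and $I(y,R)$ for the closed cube with center $y$ and side $R$.

\section{Families of cycles and their carriers}

A mod 2 cohomology class on a space is zero if and only if it pulls back to zero under every map from a finite complex. We use this often. In particular, we take all parameter spaces to be finite complexes.

We need two standard facts about $Z(k,n)$. The first concerns the filling volume $\Fill(z)$, which is the flat distance from $z$ to the empty cycle and hence is continuous.

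\begin{reftheorem} (Gromov \cite{G1}; see \cite[Proposition 2.2]{Gu}) There is $c_0 = c_0(n) > 0$ such that $F^*a = 0$ whenever every cycle of $F$ has filling volume less than $c_0$.
\end{reftheorem}

By the Federer--Fleming isoperimetric inequality, $\Fill(z) \ge c_0$ implies $|z| \ge c$.

The second fact concerns restriction, as used in \cite[Sections 3 and 4]{Gu}. If $B(p,r)$ lies in the unit ball, let $z_{p,r} \in Z(k,n)$ be the restriction of $z$ to $B(p,r)$, rescaled to unit size. It depends continuously on $(z,p,r)$, and for disjoint closed balls $B(p_j,r)$,
\begin{equation} \label{disjoint}
\sum_j r^k |z_{p_j,r}| \le |z|.
\end{equation}
The admissible pairs $(p,r)$ form a convex set containing $(0,1)$. So restricting a family to a continuously varying ball does not change its homotopy class.

Guth's variant $\V^+(\alpha)$ is the supremum of the numbers $v$ such that, for every family $F$, the class $F^*\alpha$ vanishes on an open neighborhood of $\{x : |F(x)| \le v\}$. We have $\V^+ \le \V$, and $\V^+(a) \ge c$ by \cite[Proposition 2.3]{Gu}.

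Now let $X$ be a finite complex and $\alpha \in H^*(X)$. A {\it carrier} for $\alpha$ is a closed set $A \subset X \times \R^n$ such that the pullback of $\alpha$ vanishes on the complement of $A$. A carrier for $\alpha$ is also a carrier for every Steenrod square of $\alpha$. We write $A_x \subset \R^n$ for the fiber over $x$.

We call a set periodic if it is invariant under translation by $\Z^n$. For $A \subset \R^n$ and dyadic $r \le 1$, let $N_r(A)$ be the number of dyadic cubes of side $r$ that lie in $I^n$ and meet $A$. To avoid boundary effects, we make our carriers periodic by means of the folding map
$$\phi(y) = n^{-1/2} \bigl( \operatorname{dist}(y_1,\Z), \dots, \operatorname{dist}(y_n,\Z) \bigr).$$
Note that $|\phi| \le 1/2$.

\begin{lemma} \label{base} Let $F: X \to Z(k,n)$ be a family and let $r \le 1/2$ be dyadic. Then
$$E(r) = \{ (x,y) : \Fill(F(x)_{\phi(y),r}) \ge c_0 \}$$
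is a periodic carrier for $F^*a$, and $r^k N_r(E(r)_x) \le C |F(x)|$ for every $x$.
\end{lemma}

\begin{proof} The set is closed and periodic. The map $(x,y) \mapsto F(x)_{\phi(y),r}$ is homotopic to $(x,y) \mapsto F(x)$, so Gromov's theorem shows that $E(r)$ is a carrier.

Take a maximal $3r$-separated subset of $\phi(E(r)_x)$. Each of its points $p$ has $|F(x)_{p,r}| \ge c$, so by (\ref{disjoint}) there are at most $C r^{-k} |F(x)|$ points. The balls of radius $3r$ around them cover $\phi(E(r)_x)$. On each of the $2^n$ dyadic cubes of side $1/2$ in $I^n$, the map $\phi$ is a similarity. Hence the preimage in $I^n$ of each ball meets at most $C$ dyadic cubes of side $r$.
\end{proof}

\section{Lower bounds based on Hausdorff content}

For a compact set $A \subset \R^n$, let $\HC^m_r(A)$ be the infimum of $\sum \ell(J)^m$ over finite covers of $A$ by open cubes $J$ of side at least $r$. Closed cubes give the same infimum. If $A$ is closed in the product of a space with a compact cube, then an open cover of one fiber also covers the nearby fibers. So $\HC^m_r(A_x)$ is upper semicontinuous in $x$.

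\begin{ML} There is $\eta = \eta(n) > 0$ with the following property. Let $0 \le i \le n-1$, let $m = n-i$, and let $\delta \le 1$ be dyadic. Let $X$ be a finite complex and let $\alpha \in H^d(X)$ with $d \ge i$. Suppose that $A \subset X \times I^n$ is closed, that the pullback of $\alpha$ vanishes on $(X \times I^n) \setminus A$, and that $\HC^m_\delta(A_x) < \eta$ for every $x$. Then $Sq_i^P \alpha = 0$ whenever $2^P \ge \delta^{-m}$.
\end{ML}

The proof uses three lemmas: one about Steenrod squares, one about dyadic content, and one about random simplices.

\begin{lemma} \label{filtration} Let $f: X \to Y$ be a simplicial map of finite complexes, and let $X_p$ be the preimage of the $p$-skeleton of $Y$. Suppose that $\alpha \in H^d(X)$ vanishes on $X_{p-1}$, where $d \ge i$ and $p > i$. Then $Sq_i \alpha$ vanishes on $X_{2p-i-1}$.
\end{lemma}

\begin{proof} Call $f(v)$ the color of the vertex $v$. Then $X_p$ is the subcomplex of simplices with at most $p+1$ colors. Order the vertices of $X$ so that the vertices of each color are consecutive. Since $\alpha$ comes from $H^d(X,X_{p-1})$, it is represented by a simplicial cocycle $u$ that vanishes on all simplices with at most $p$ colors.

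The class $Sq_i \alpha$ is represented by Steenrod's product $u \cup_i u$ \cite{Ste}. Its value on a simplex $\sigma$ with vertices $v_0 < \dots < v_{2d-i}$ is a sum of terms $u(\sigma') u(\sigma'')$ of the following form. One chooses $i+1$ cut points $0 \le j_0 < \dots < j_i \le 2d-i$, and gives the intervals $[0,j_0], [j_0,j_1], \dots, [j_i,2d-i]$ alternately to the faces $\sigma'$ and $\sigma''$.

Suppose a color does not occur at any cut point. Its vertices in $\sigma$ are consecutive, so they lie in a single interval and belong to only one of the two faces. Hence $\sigma'$ and $\sigma''$ share at most $i+1$ colors. In a non-zero term each face has at least $p+1$ colors, so $\sigma$ has at least $2(p+1)-(i+1) = 2p-i+1$ colors. Therefore $u \cup_i u$ vanishes on $X_{2p-i-1}$.
\end{proof}

Fix $i$, $m$ and $\delta$ as in Main Lemma 1. A {\it cell} is a dyadic cube of side $\delta$ in $I^n$. For a set $\Gamma$ of cells, let $h(\Gamma)$ be the minimum of $\sum (\ell(J)/\delta)^m$ over collections of dyadic cubes $J \subset I^n$, of side at least $\delta$, such that each cell of $\Gamma$ lies in one of them. The function $h$ is monotone and takes integer values. Define the {\it hull} of $\Gamma$ by
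$$\overline{\Gamma} = \{ \text{cells } q : h(\Gamma \cup \{q\}) = h(\Gamma) \}.$$

\begin{lemma} \label{hull} We have $\Gamma \subset \overline{\Gamma}$ and $h(\overline{\Gamma}) = h(\Gamma)$. If $\Gamma \subset \Gamma'$, then $\overline{\Gamma} \subset \overline{\Gamma'}$. If a hull is strictly contained in another set of cells, then the larger set has strictly larger $h$.
\end{lemma}

\begin{proof} We first check that
\begin{equation} \label{submod}
h(\Gamma \cup \Gamma') + h(\Gamma \cap \Gamma') \le h(\Gamma) + h(\Gamma').
\end{equation}
List the cubes of an optimal cover of $\Gamma$ and of an optimal cover of $\Gamma'$, keeping repetitions. Select one copy of each maximal cube in the list. The selected cubes cover $\Gamma \cup \Gamma'$ and have disjoint interiors. A cell of $\Gamma \cap \Gamma'$ lies in at least two cubes of the list, and only one of these is selected. So the remaining cubes cover $\Gamma \cap \Gamma'$, which proves (\ref{submod}).

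If $\Gamma \subset \Gamma'$ and $q \in \overline{\Gamma}$, then (\ref{submod}) for $\Gamma \cup \{q\}$ and $\Gamma'$ gives $h(\Gamma' \cup \{q\}) \le h(\Gamma')$. Thus $\overline{\Gamma} \subset \overline{\Gamma'}$. It follows that we can add the cells of $\overline{\Gamma}$ to $\Gamma$ one at a time without changing $h$. Finally, a set strictly containing $\overline{\Gamma}$ contains $\Gamma \cup \{q\}$ for some $q \notin \overline{\Gamma}$, so its $h$ exceeds $h(\Gamma) = h(\overline{\Gamma})$.
\end{proof}

Let $Y$ be the simplicial complex whose vertices are the hulls with $h \le 4^n \eta \delta^{-m}$ and whose simplices are the chains under inclusion. We will take $\eta < 4^{-n}$. Since $h$ is a non-negative integer which strictly increases along a chain,
\begin{equation} \label{dimY}
\dim Y < \delta^{-m}.
\end{equation}
For a simplex $\tau$ of $Y$, let $\Omega(\tau) \subset I^n$ be the union of the cells of its smallest vertex. If $\tau'$ is a face of $\tau$, then $\Omega(\tau) \subset \Omega(\tau')$.

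\begin{lemma} \label{section} If $\eta(n)$ is small enough, there is a continuous map $s$ from the $i$-skeleton of $Y$ to $I^n$ such that $s(\tau) \cap \Omega(\tau) = \emptyset$ for each simplex $\tau$ of dimension at most $i$.
\end{lemma}

\begin{proof} Let $y_0, \dots, y_i$ be independent uniform points of $I^n$. Their convex hull meets a given cube of side $\ell \le 1$ with probability at most $C \ell^{m}$. To see this, take an $\ell$-net of at most $C\ell^{-i}$ points $t$ in the standard $i$-simplex. If the convex hull meets the cube, then one of the points $\sum t_j y_j$ lies within $C\ell$ of its center. For each $t$ this has probability at most $C\ell^n$, because some $t_j$ is at least $1/(i+1)$.

For $-1 \le j \le i$, let $p_\tau(y_0, \dots, y_j)$ be the probability that the convex hull of $y_0, \dots, y_i$ meets $\Omega(\tau)$, when the listed points are fixed and the others are random. Summing the last estimate over an optimal cover, we see that with no points fixed, $p_\tau \le C\eta$ for all $\tau$. Call this bound $\gamma_{-1}$ and put $\gamma_j = (j+1)! \, \gamma_{j-1}$. We fix $\eta < 4^{-n}$ so small that $\gamma_{n-1} < 1$.

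By induction on $j \le i$, we choose a point $y_\tau \in I^n$ for each $j$-simplex $\tau$ so that
\begin{equation} \label{flag}
p_\tau(y_{\tau_0}, \dots, y_{\tau_j}) \le \gamma_j
\end{equation}
for each of the $(j+1)!$ flags $\tau_0 \subset \dots \subset \tau_j = \tau$ with $\dim \tau_l = l$. For a given flag, the average of $p_\tau(y_{\tau_0}, \dots, y_{\tau_{j-1}}, y)$ over $y$ is $p_\tau(y_{\tau_0}, \dots, y_{\tau_{j-1}})$. This is at most $\gamma_{j-1}$. For $j = 0$ that is the bound above, and for $j > 0$ it follows from the inductive hypothesis, since $\Omega(\tau) \subset \Omega(\tau_{j-1})$. So for some $y$ the sum over all the flags is at most $\gamma_j$, and we let $y_\tau$ be this point.

Let $s$ send the barycenter of $\tau$ to $y_\tau$ and be affine on the barycentric subdivision. Then $s(\tau)$ is the union, over the flags, of the convex hulls of $y_{\tau_0}, \dots, y_{\tau_j}$. If one of these met $\Omega(\tau)$, the probability in (\ref{flag}) would be 1.
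\end{proof}

\begin{proof}[Proof of Main Lemma 1] Let $\Gamma(x)$ be the set of cells meeting $A_x$. Cover $A_x$ by open cubes $J$ of side at least $\delta$ with $\sum \ell(J)^m < \eta$. Each $J$ meets at most $2^n$ dyadic cubes with side in $[\ell(J), 2\ell(J))$, and these contain every cell that meets $J$. Hence $h(\Gamma(x)) \le 4^n \eta \delta^{-m}$.

Since $A$ is closed, each $x$ has a neighborhood on which $\Gamma(x') \subset \Gamma(x)$. Subdivide $X$ so that the closed star of each vertex lies in one of these neighborhoods. For a simplex $\sigma$, let $\Gamma_\sigma$ be the union of the sets $\Gamma(x)$ as $x$ ranges over the closed simplices containing $\sigma$. Then $\Gamma_\sigma$ lies in a single $\Gamma(x)$, so its hull is a vertex of $Y$. Also $\sigma \subset \sigma'$ implies $\Gamma_{\sigma'} \subset \Gamma_\sigma$. By Lemma \ref{hull}, sending the barycenter of $\sigma$ to $\overline{\Gamma_\sigma}$ defines a simplicial map $f$ from the barycentric subdivision of $X$ to $Y$.

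Suppose that $x$ lies in the simplex of the subdivision given by $\sigma_0 \subset \dots \subset \sigma_l$, and let $\tau$ be the image of this simplex. Then $x \in \sigma_l$, and the smallest vertex of $\tau$ is $\overline{\Gamma_{\sigma_l}}$. Therefore $A_x \subset \Omega(\tau)$. By Lemma \ref{section}, the map $x \mapsto (x, s(f(x)))$ sends $X_i$ into the complement of $A$. Hence $\alpha$ vanishes on $X_i$.

We now apply Lemma \ref{filtration} with $p = i+1, i+2, i+4, \dots$. After $P$ steps we find that $Sq_i^P \alpha$ vanishes on $X_{i+2^P-1}$. If $2^P \ge \delta^{-m}$, this is all of $X$ by (\ref{dimY}).
\end{proof}

\begin{proof}[Proof of Theorem 1] Let $m = n-i$. Steenrod squares do not decrease $\V^+$, so we may assume that $P \ge m$. Put $\delta = 2^{-\lfloor P/m \rfloor}$ and take $0 < v < \V^+(\alpha)$.

Given a family $F$, consider the family $F(x)_{\phi(y),\delta}$ on $X \times I^n$. The pullback of $F^*\alpha$ vanishes on an open set containing all $(x,y)$ where this cycle has volume at most $v$. Let $A$ be the complement of that open set. The count in Lemma \ref{base} gives
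$$\HC^m_\delta(A_x) \le \delta^m N_\delta(A_x) \le C \delta^{m-k} |F(x)| / v.$$
So the open set $U = \{x : \HC^m_\delta(A_x) < \eta\}$ contains every $x$ with $|F(x)| \le c \delta^{k-m} v$. Applying Main Lemma 1 to each finite complex mapping to $U$, we see that $F^* Sq_i^P \alpha$ vanishes on $U$. Since $\delta^{k-m} \sim 2^{\frac{m-k}{m}P}$, the inequality follows.

Using it once for each $i$, starting from $\V^+(a) \ge c$, gives $\V(a_Q) \ge c\, w(Q)$. The opposite bound is Guth's.
\end{proof}

For later use, we restate Main Lemma 1 as an operation on carriers. For a closed set $A \subset \R^n$ and dyadic numbers $r \le R$, define
$$\Theta^m_{r,R} A = \{ y : \HC^m_r(A \cap I(y,R)) \ge \eta R^m \}.$$
We apply $\Theta^m_{r,R}$ to closed subsets of $X \times \R^n$ fiber by fiber. The result is closed, by upper semicontinuity, and it is periodic if $A$ is.

\begin{lemma} \label{theta} Let $1 \le m \le n$, and let $A$ be a carrier for a class $\alpha$ of degree at least $n-m$. If $2^P \ge (R/r)^m$, then $\Theta^m_{r,R} A$ is a carrier for $Sq_{n-m}^P \alpha$.
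\end{lemma}

\begin{proof} Let $t \mapsto (x(t),y(t))$ map a finite complex $X'$ into the complement of $\Theta^m_{r,R} A$. Identify each cube $I(y(t),R)$ with $I^n$ by translating and scaling. Then $A$ pulls back to a closed subset of $X' \times I^n$ which satisfies the hypotheses of Main Lemma 1 with $\delta = r/R$. So $Sq_{n-m}^P \alpha$ pulls back to zero on $X'$.
\end{proof}

\section{Lower bounds based on summing over scales}

The set $\Theta^m_{r,R} A$ marks the places where $A$ has a definite amount of $m$-dimensional content at scale $R$. It can be large at every scale, as it is when $A$ is an $m$-plane. The next lemma says that it cannot look more than $m$-dimensional at many scales unless $A$ is correspondingly large.

\begin{ML} There is a dyadic number $K = K(n) \ge 4$ with the following property. Let $1 \le m < m' \le n$ be integers, let $A \subset \R^n$ be closed and periodic, and let $r \le 1$ be dyadic. Then, summing over dyadic $R$,
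$$\sum_{r \le R \le 1} R^m N_R \bigl( \Theta^{m'}_{R,KR} \, \Theta^m_{r,R} A \bigr) \le C r^m N_r(A).$$
\end{ML}

\begin{proof} We define $g(J)$ for all dyadic cubes $J \subset \R^n$ of side at least $r$. If $\ell(J) = r$, then $g(J)$ is $r^m$ if $J$ meets $A$ and $0$ otherwise. For larger cubes, $g(J)$ is the smaller of $\ell(J)^m$ and the sum of $g$ over the $2^n$ children of $J$. By induction, $\HC^m_r(A \cap J) \le g(J)$. For $r \le R \le 1$, let $G(R)$ be the sum of $g$ over the dyadic cubes of side $R$ in $I^n$. Then $G$ is non-increasing and $G(r) = r^m N_r(A)$.

Fix $R$, and put $B = \Theta^m_{r,R} A$ and $D = \Theta^{m'}_{R,KR} B$. Call a dyadic cube $J$ of side $R$ {\it heavy} if $g(J) \ge 3^{-n} \eta R^m$. A cube $I(y',R)$ meets at most $3^n$ dyadic cubes of side $R$, and if $y' \in B$ then one of them is heavy.

Suppose that $y \in D$. Then $B \cap I(y,KR)$ meets at least $\eta K^{m'}$ dyadic cubes of side $R$. Each of these intersects a heavy cube contained in $I(y,(K+3)R)$. So $I(y,2KR)$ contains at least $3^{-n} \eta K^{m'}$ heavy cubes. It meets at most $4^n$ dyadic cubes of side $KR$, and so one of these cubes $J$ obeys
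$$\sum_{J' \subset J, \ \ell(J') = R} g(J') \ \ge \ 36^{-n} \eta^2 K^{m'} R^m.$$
We choose $K \ge 2 \cdot 36^n \eta^{-2}$. Since $m' \ge m+1$, the right side is at least $2(KR)^m$. As $g(J) \le (KR)^m$, we get
\begin{equation} \label{drop}
\Bigl( \sum_{J' \subset J, \ \ell(J') = R} g(J') \Bigr) - g(J) \ \ge \ (KR)^m.
\end{equation}

First suppose that $KR \le 1$. The left side of (\ref{drop}) is non-negative for every dyadic cube $J$ of side $KR$, and its sum over $J \subset I^n$ is $G(R) - G(KR)$. So at most $(KR)^{-m} (G(R) - G(KR))$ cubes in $I^n$ obey (\ref{drop}). By periodicity, every point of $D$ lies within distance $CR$ of an integer translate of one of them. Therefore
$$R^m N_R(D) \le C \bigl( G(R) - G(KR) \bigr).$$
The sum of the right side over $R$ telescopes to at most $C (\log_2 K) G(r)$.

There are at most $\log_2 K$ values of $R$ with $KR > 1$. For these, $N_R(D) \le K^n$. If $D$ is not empty, then $I^n$ contains a heavy cube, and so $R^m \le C G(R) \le C G(r)$. Each of these terms is therefore at most $C G(r)$.
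\end{proof}

Now we combine the two main lemmas. In the next statement, it is essential that the constant does not depend on $S$.

\begin{lemma} \label{cover} Let $F: X \to Z(k,n)$ be a family and let $S$ be a finite set of indices. There are open sets $U_Q \subset X$, for $Q \in S$, such that $F^*a_Q$ vanishes on $U_Q$ and, for every $x \in X$,
$$\sum_{Q \in S : \ x \notin U_Q} w(Q) \le C |F(x)|.$$
\end{lemma}

\begin{proof} First we convert each index $Q$ into a list of dimensions and scales. Put $L = n \log_2 K$. Let $m_1 < \dots < m_t$ be the integers $m \in \{k+1, \dots, n\}$ with $Q_{n-m} \ge L$. We call this list, which may be empty, the {\it pattern} of $Q$. Put $m_0 = k$, and define dyadic scales $r_0 \le \dots \le r_t = 1$ by
$$r_j / r_{j-1} = 2^{\lfloor (Q_{n-m_j} - L)/m_j \rfloor}, \qquad 1 \le j \le t.$$
The pattern and the scales determine each entry of $Q$ up to a bounded error. So at most $C$ indices have the same pattern and scales. Moreover,
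\begin{equation} \label{weight}
w(Q) \sim \prod_{j=1}^t (r_j/r_{j-1})^{m_j - k} = \prod_{j=0}^{t-1} r_j^{m_j - m_{j+1}}.
\end{equation}
We also fix a dyadic number $r_{-1} \le 1/2$, the same for all $Q \in S$, which is smaller than all of their scales.

Next we build a carrier for $F^*a_Q$. Starting from the set $E_0 = E(r_{-1})$ of Lemma \ref{base}, define
$$B_j = \Theta^{m_j}_{r_{j-1},r_j} E_j \quad (0 \le j \le t), \qquad E_{j+1} = \Theta^{m_{j+1}}_{r_j,Kr_j} B_j \quad (0 \le j < t).$$
All these sets are closed and periodic. Let $\alpha_k = F^*a$, and let $\alpha_m = Sq_{n-m}^{Q_{n-m}} \alpha_{m-1}$ for $k < m \le n$, so that $\alpha_n = F^*a_Q$. A carrier for one of these classes is a carrier for all the later ones.

We claim that $B_j$ is a carrier for $\alpha_{m_j}$. For $j = 0$, Lemma \ref{theta} shows that $B_0$ is a carrier for $Sq_{n-k}^P \alpha_k$ when $P$ is large. This class equals $\alpha_k$, because $Sq_{n-k} = Sq^0$ in degree $n-k$. Now assume the claim for some $j < t$, and put $m = m_{j+1}$. Then $B_j$ is a carrier for $\alpha_{m-1}$. Since $2^L \ge K^m$, Lemma \ref{theta} shows that $E_{j+1}$ is a carrier for $Sq_{n-m}^L \alpha_{m-1}$. Since $2^{Q_{n-m} - L} \ge (r_{j+1}/r_j)^m$, the same lemma shows that $B_{j+1}$ is a carrier for $\alpha_m$. This proves the claim.

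Thus $B_t$ is a carrier for $F^*a_Q$. Let $y_*$ be the center of $I^n$, and define
$$U_Q = \{ x : (x,y_*) \notin B_t \}.$$
This set is open, and $F^*a_Q$ vanishes on it.

Finally we estimate the sum. Fix $x$ and a pattern, and put
$$\mu_j = r_{j-1}^{m_j} N_{r_{j-1}} \bigl( (E_j)_x \bigr).$$
The set $E_j$ and the number $\mu_j$ make sense for any dyadic scales $r_{-1} \le r_0 \le \dots \le r_{j-1} \le 1$, and they do not depend on the later scales. By Lemma \ref{base}, $\mu_0 \le C|F(x)|$. Main Lemma 2, applied to $(E_j)_x$, says that
$$\sum_{r_j : \ r_{j-1} \le r_j \le 1} r_j^{m_j - m_{j+1}} \mu_{j+1} \le C \mu_j.$$
Summing first over $r_{t-1}$, then over $r_{t-2}$, and so on, we get
\begin{equation} \label{total}
\sum_{r_0, \dots, r_{t-1}} \mu_t \prod_{j=0}^{t-1} r_j^{m_j - m_{j+1}} \le C |F(x)|.
\end{equation}
(For the empty pattern, the left side is $\mu_0$.)

If $x \notin U_Q$, then $\HC^{m_t}_{r_{t-1}}((E_t)_x \cap I^n) \ge \eta$, and so $\mu_t \ge \eta$ for the scales of $Q$. By (\ref{weight}), the corresponding term of (\ref{total}) is at least $c\, w(Q)$. Each term corresponds to at most $C$ indices, and there are $2^{n-k}$ patterns. The lemma follows.
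\end{proof}

\begin{thmtwo} (Lower bounds) $\V(\sum_{S \in \mathcal{S}} a_S) \ge c(n) \min_{S \in \mathcal{S}} W(S)$.
\end{thmtwo}

\begin{proof} A family $F$ that detects the sum must detect $a_S$ for some $S \in \mathcal{S}$. Take the open sets $U_Q$ of Lemma \ref{cover}. Each $F^*a_Q$ lifts to $H^*(X,U_Q)$, so $F^*a_S$ lifts to $H^*(X, \bigcup U_Q)$, as in Lusternik--Schnirelmann theory. Since $F^*a_S \ne 0$, some point $x$ lies in none of the $U_Q$. At this point $W(S) \le C|F(x)|$.
\end{proof}

\section{Sums of families of bent planes}

For an index $Q$ and $1 \le j \le n-k$, put $e_j(Q) = Q_0 + \dots + Q_{j-1}$. By a {\it $j$-slice} we mean a plane $\{p\} \times \R^{n-j}$ with $p \in \R^j$. We use two results from \cite{Gu}.

\begin{reftheorem} (Guth \cite[Section 5]{Gu}) For each index $Q$ there is a family $F_Q: X_Q \to Z(k,n)$ with the following properties.

1. $F_Q$ detects $a_Q$.

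2. For $1 \le j \le n-k$, each cycle of $F_Q$ lies in a union of at most $2^{e_j(Q)}$ $j$-slices.

3. $F_Q$ is homotopic to a family $G_Q$ whose cycles have volume at most $C w(Q)$.
\end{reftheorem}

In the notation of \cite{Gu}, $F_Q$ is the family of parallel planes $F_{k,n}(Q)$. The family $G_Q$ is $\Psi F_{k,n}(Q)$, obtained from it by rotating, dilating and bending.

\begin{reflemma} (Guth's Vanishing Lemma \cite[Section 4]{Gu}) Let $\alpha \in H^*(X)$, and suppose that the pullback of $\alpha$ vanishes on an open set $U \subset \mathbb{S}^i \times X$. If $U$ contains $(\theta,x)$ or $(-\theta,x)$ for every $\theta$ and $x$, then $Sq_i \alpha = 0$.
\end{reflemma}

To control cancellation, we need to know which towers $F_Q$ does not detect.

\begin{lemma} \label{slices} Let $1 \le j \le n-k$, and suppose that $F$ detects $a_Q$. Then some cycle of $F$ does not lie in any union of fewer than $2^{e_j(Q)}$ $j$-slices.
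\end{lemma}

\begin{proof} Put $e = e_j(Q)$. We can write $F^*a_Q = Sq_{i_e} \cdots Sq_{i_1} \beta$, where every $i_l \le j-1$ and $\beta$ is the pullback of a tower. View each $\mathbb{S}^{i_l}$ as a unit sphere in $\R^j \times \{0\}$. Put $s = 3^{-e-2}$, choose a dyadic number $r < s/\sqrt{n}$, and let $A_0 = E(r)$. This is a carrier for $\beta$. For $1 \le l \le e$, define closed sets
$$A_l = \{ (x,y) : \text{for some } \theta \in \mathbb{S}^{i_l}, \text{ both points } y \pm 3^l s \theta \text{ lie in } (A_{l-1})_x \}.$$

If $A_{l-1}$ is a carrier for a class $\gamma$, then $A_l$ is a carrier for $Sq_{i_l} \gamma$. Indeed, given a map $t \mapsto (x(t),y(t))$ from a finite complex to the complement of $A_l$, we apply the Vanishing Lemma to the set of $(\theta,t)$ with $(x(t), y(t) + 3^l s\theta) \notin A_{l-1}$.

So $A_e$ is a carrier for the non-zero class $F^*a_Q$. It must therefore contain a point $(x,y_0)$ with $y_0 = (1/4, \dots, 1/4)$. Unwinding the definitions produces a binary tree whose $2^e$ leaves are points of $(A_0)_x$. They lie in the plane $y_0 + \R^j \times \{0\}$, within distance $1/6$ of $y_0$. Two leaves that branch apart at step $l$ are at distance at least
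$$2 \cdot 3^l s - 2(3 + \dots + 3^{l-1}) s > 3s.$$
In this region $\phi(y) = y/\sqrt{n}$. Hence no $j$-slice meets two of the $2^e$ closed balls $B(\phi(y),r)$ given by the leaves $y$. But $F(x)$ has non-zero restriction to each of these balls.
\end{proof}

Write $Q \preceq Q'$ if $e_j(Q) \le e_j(Q')$ for every $j$. This is a partial order on indices. Lemma \ref{slices} and properties 2 and 3 give
\begin{equation} \label{triangular}
G_{Q'}^* a_Q = 0 \quad \text{unless } Q \preceq Q'.
\end{equation}
On the other hand, summation by parts gives
$$\log_2 w(Q) = \sum_{j=1}^{n-k} \frac{k}{(n-j)(n-j+1)} \, e_j(Q).$$
All the coefficients are positive, and the numbers $e_j(Q)$ determine $Q$. Summing $n-k$ geometric series, we get
\begin{equation} \label{geometric}
\sum_{Q \preceq Q'} w(Q) \le C w(Q').
\end{equation}

\begin{thmtwo} (Upper bounds) $\V(\sum_{S \in \mathcal{S}} a_S) \le C(n) \min_{S \in \mathcal{S}} W(S)$.
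\end{thmtwo}

\begin{proof} Let $S_0 \in \mathcal{S}$ attain the minimum, and let $D$ be the set of all $Q$ such that $Q \preceq Q'$ for some $Q' \in S_0$. By (\ref{geometric}), $W(D) \le C W(S_0)$.

List the elements of $D$ as $Q^1, Q^2, \dots$ in such a way that $Q^l \preceq Q^{l'}$ implies $l \le l'$. For $S \subset D$, put $\nu(S) = \sum_{Q^l \in S} 2^l$. Among the members of $\mathcal{S}$ contained in $D$, let $T$ be the one with the smallest $\nu$. Define a family $G$ on $\prod_{Q' \in T} X_{Q'}$ by
$$G \bigl( (x_{Q'})_{Q' \in T} \bigr) = \sum_{Q' \in T} G_{Q'}(x_{Q'}).$$
Its cycles have volume at most $C W(T) \le C W(D) \le C W(S_0)$. It remains to show that $G$ detects $\sum_{S \in \mathcal{S}} a_S$.

The space $Z(k,n)$ is an $(n-k-1)$-connected topological group, so addition pulls $a$ back to $a \otimes 1 + 1 \otimes a$. Steenrod squares are additive, so the same holds for every $a_Q$. Hence $G^*a_Q$ is the sum of the classes $G_{Q'}^* a_Q$ pulled back from the factors.

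For each $Q' \in T$, choose a homology class $h_{Q'}$ of $X_{Q'}$, of the same degree as $a_{Q'}$, with $\langle G_{Q'}^* a_{Q'}, h_{Q'} \rangle = 1$. Let $h$ be the cross product of these classes. For $S \in \mathcal{S}$, expanding the product gives
$$\langle G^*a_S, h \rangle = \sum_{\psi : S \to T} \ \prod_{Q' \in T} \langle G_{Q'}^* a_{\psi^{-1}(Q')}, h_{Q'} \rangle.$$

Consider a non-zero term. By (\ref{triangular}), $Q \preceq \psi(Q)$ for all $Q \in S$, and in particular $S \subset D$. Each class $a_{\psi^{-1}(Q')}$ has the same degree as $a_{Q'}$. So if $\psi^{-1}(Q')$ contains $Q'$, it contains nothing else. If it does not contain $Q'$, then all its elements come before $Q'$ in our list, and $\nu(\psi^{-1}(Q')) < \nu(\{Q'\})$. Should the second case occur for even one $Q'$, we would have $\nu(S) < \nu(T)$, contrary to the choice of $T$.

Therefore the only non-zero term has $S = T$ and $\psi$ equal to the identity. This term equals 1, and so $\langle G^* \sum_{S \in \mathcal{S}} a_S, h \rangle = 1$.
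\end{proof}

\section{Degrees and ranks}

We first check Example 3. Write $|Q| = \sum Q_i$. For $i \le n-k-1$, the operation $Sq_i$ at most doubles the degree $d$, and it at least doubles $d - (n-k-1)$. So
$$2^{|Q|} \le \deg a_Q \le (n-k) 2^{|Q|}.$$
Suppose that $a_S$ has degree $d > 0$. Since $w(Q) \ge 2^{|Q|/(k+1)}$, we have
$$W(S) \ge c \sum_{Q \in S} (\deg a_Q)^{\frac{1}{k+1}} \ge c\, d^{\frac{1}{k+1}}.$$
Also, every $Q \in S$ obeys $Q \preceq (\lfloor \log_2 d \rfloor, 0, \dots, 0)$, so $W(S) \le C d^{\frac{n-k}{n}}$ by (\ref{geometric}). Theorem 2 now gives the two bounds. They are attained by $Sq_{n-k-1}^P a$ and $Sq_0^P a$ respectively.

\begin{proof}[Proof of Theorem 3] Let $q(V)$ be the number of indices with $w(Q) \le V$. These are the lattice points of the simplex
$$Q_i \ge 0, \qquad \sum_i \frac{n-k-i}{n-i} Q_i \le \log_2 V.$$
The product of the coefficients is $\binom{n}{k}^{-1}$. Comparing the number of lattice points with the volume,
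$$q(V) = (1 + o(1)) \binom{n}{k} \frac{(\log_2 V)^{n-k}}{(n-k)!}.$$

A class restricts to zero on $\{|z| \le V\}$ exactly when no family in this subspace detects it. By Theorem 2, the monomials with $W(S) > CV$ restrict to zero. The remaining monomials involve only indices of weight at most $CV$, so $b(V) \le 2^{q(CV)}$.

By Theorem 2 again, no non-trivial sum of monomials with $W(S) \le cV$ restricts to zero. We may assume $c \le 1$. For large $V$, put $V' = cV/q(V)$. Every set $S$ of indices of weight at most $V'$ has $W(S) \le q(V') V' \le cV$. Hence $b(V) \ge 2^{q(V')}$. Both $\log V'$ and $\log CV$ are $(1+o(1)) \log V$, and the theorem follows.
\end{proof}

\end{document}
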